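\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={453pt,686pt},centering]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Conj}[Th]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\AH}{X_{\mathrm{AH}}}
\newcommand{\tAH}{\widetilde X_{\mathrm{AH}}}
\newcommand{\TN}{X_{\mathrm{TN}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
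\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Id}{Id}

\title{Positive Einstein metrics of arbitrarily small diameter\\
in dimensions six and seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A compact Einstein manifold with $\Ric_g=(n-1)g$ has diameter at most $\pi$.
It has been conjectured that its diameter is also bounded below by a positive constant depending only on $n$.
Such a bound holds for homogeneous metrics, and in general it would rule out scale separation in Freund-Rubin compactifications.
We disprove the conjecture.
For $n=6$ and $n=7$ we construct smooth, closed, simply connected Einstein manifolds with $\Ric_g=(n-1)g$ whose diameters tend to zero.
The starting point is a left-invariant metric on a nilpotent group, invariant under a finite group of automorphisms.
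Gravitational instantons are glued in along fixed point sets, and the negative mass of the Atiyah-Hitchin metric is balanced against the Ricci curvature of the group.
\end{abstract}

\section{Introduction and motivation}

This paper is about the size of compact Einstein manifolds of positive scalar curvature.
All metrics are Riemannian, and we normalize the Einstein equation on an $n$-dimensional manifold $M$ as
\begin{equation}\label{eq:einstein}
 \Ric_g=(n-1)\,g .
\end{equation}
Myers' theorem gives $\diam(M,g)\le\pi$. We ask whether there is a bound in the other direction.

In dimension six the simply connected homogeneous solutions of \eqref{eq:einstein} form a finite list.
Nikonorov and Rodionov~\cite{NR} reduced their classification to left-invariant metrics on $S^3\times S^3$ with finite isotropy group.
Belgun, Cort\'es, Haupt and Lindemann~\cite{BCHL} treated isotropy groups of order greater than two, and Gu and Qi~\cite{GQ} have settled the remaining cases.
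In any fixed dimension, homogeneous solutions cannot be arbitrarily small.
Indeed, their curvature is bounded in terms of $n$~\cite{BLS}.
One of small diameter would therefore be almost flat and have infinite fundamental group~\cite{Gromov}, contrary to Myers' theorem.
After a study of sphere quotients and Sasaki-Einstein manifolds, the same conclusion was proposed without any symmetry assumption.

\begin{Conj}[Collins-Jafferis-Vafa-Xu-Yau~\cite{CJVXY}]\label{conj}
The diameter of a compact solution of \eqref{eq:einstein} is bounded below, and the first non-zero eigenvalue $\lambda_1$ of its Laplacian is bounded above, by positive constants depending only on $n$.
\end{Conj}

Our main result shows that this is false.

\begin{Th}\label{thm:main}
Let $n=6$ or $n=7$. There is a constant $C$ such that, for every sufficiently large integer $N$, there is a smooth, closed, simply connected Riemannian $n$-manifold $(M_N,g_N)$ with
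\[
 \Ric_{g_N}=(n-1)\,g_N \qquad\text{and}\qquad \frac{1}{CN}\le\diam(M_N,g_N)\le\frac{C}{N}.
\]
\end{Th}

The proof concludes in section~\ref{sec:proof}.
A closed manifold with $\Ric\ge0$ has $\lambda_1\ge\pi^2/\diam^2$~\cite{ZY}, so $\lambda_1(M_N,g_N)\ge\pi^2N^2/C^2$.
Taking Riemannian products, with the factors scaled to the same Einstein constant, gives the following.

\begin{Cor}
Both assertions of Conjecture~\ref{conj} fail in every dimension $n=6k+7l>0$ with integers $k,l\ge0$. In particular they fail for all $n\ge30$.
\end{Cor}

Let us describe the mechanism.
We take a torus bundle over a flat four-torus, with curvature of order $N$ and fibres of size $\eps=N^{-2}$.
It is modelled on a nilpotent group, which for $n=6$ is the product of two Heisenberg groups, a contraction of $S^3\times S^3$.
Its Ricci curvature has order $\eps$ and is negative along the base.
We divide by a finite group and glue in Atiyah-Hitchin manifolds along fixed point sets; for $n=7$ we also use Taub-NUT spaces.
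The Atiyah-Hitchin metric has negative mass.
Cutting it off produces a second contribution of order $\eps$, which is positive along the base and negative along the fibre.
For suitable radii the two contributions add up, on average, to $\eps$ times the metric.
We show that this average is the only obstruction to solving $\Ric_g=\eps g$.
The diameter stays bounded as $\eps\to0$, and rescaling gives the theorem.

Several of these ideas come from elsewhere.
Balancing orientifold planes against a large flux is due to DeWolfe, Giryavets, Kachru and Taylor~\cite{DGKT}, and an orientifold six-plane is known to lift to the Atiyah-Hitchin manifold~\cite{Sen}.
The closest earlier work known to us is that of Cribiori, Junghans, Van Hemelryck, Van Riet and Wrase~\cite{CJVVW}, continued in~\cite{VH}.
They argue that certain orientifolds of the Iwasawa manifold should lift to Einstein seven-manifolds of small diameter.
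Their solutions are perturbative and are not constructed near the orientifold planes.
We use a different configuration, with disjoint fixed point sets as in Joyce's examples~\cite{Joyce}, and with instantons of both orientations, as considered for Eguchi-Hanson spaces in~\cite{BK}.
The gluing of ALF instantons into a collapsing circle bundle follows Foscolo's construction of Ricci-flat metrics on the K3 surface~\cite{Foscolo}.

We close the introduction with the physical meaning of Theorem~\ref{thm:main}.
One motivation for the classification in~\cite{BCHL} is that positive Einstein manifolds give Freund-Rubin backgrounds $\mathrm{AdS}_4\times M$.
These solve massive type IIA supergravity if $n=6$~\cite{Romans} and eleven-dimensional supergravity if $n=7$~\cite{FR}.
In the normalization \eqref{eq:einstein} the radius of $\mathrm{AdS}_4$ is a fixed number.
The background looks four-dimensional only if $M$ is much smaller than this radius, a property called scale separation, and whether this can happen is an old question; see for example~\cite{ADHL}.
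Theorem~\ref{thm:main} gives smooth, exact, source-free solutions of both theories in which the ratio of the two lengths tends to zero.
The masses of all massive spin-two Kaluza-Klein modes tend to infinity in AdS units.
We do not claim that these solutions are supersymmetric or stable.

\section{Preliminaries}\label{sec:prelim}

We write $\Delta=-\nabla^*\nabla$ on functions, $\Delta_L$ for the Lichnerowicz Laplacian, $\delta^*$ for the symmetrized covariant derivative, and $\cB_gh=\delta_gh+\frac12d\tr_gh$ for the Bianchi operator.
We shall use the standard identities~\cite{Besse}
\begin{equation}\label{eq:bianchi}
\begin{gathered}
 \Ric_g'(h)=\tfrac12\Delta_Lh-\delta_g^*\cB_gh,\qquad \cB_g(\Ric_g)=\cB_g(g)=0,\\
 2\cB_g\delta_g^*\xi=\nabla^*\nabla\xi-\Ric_g(\xi).
\end{gathered}
\end{equation}
Consider a torus bundle over a flat four-manifold with parallel orthonormal coframe $e^1,\dots,e^4$.
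Let $e^{4+j}$ be constant multiples of connection forms, and put $\Omega^j=de^{4+j}$.
The metric $\sum_\alpha(e^\alpha)^2$ has Ricci tensor
\begin{equation}\label{eq:KK}
 \Ric_{kl}=-\tfrac12\sum_{j,p}\Omega^j_{kp}\Omega^j_{lp},\quad
 \Ric_{4+i,4+j}=\tfrac14\sum_{k,l}\Omega^i_{kl}\Omega^j_{kl},\quad
 \Ric_{k,4+j}=\tfrac12\sum_l\partial_l\Omega^j_{kl},
\end{equation}
where $k,l,p\le4$.

Next we recall the two instantons. We denote the unit circle bundle of a Hermitian line bundle $L$ by $S(L)$.
The Hopf map
\[
 y=\big(2\operatorname{Re}\bar z_1z_2,\ 2\operatorname{Im}\bar z_1z_2,\ |z_1|^2-|z_2|^2\big)
\]
identifies $\CC^2\setminus0$ with $S(H)$ for a line bundle $H$ over $\RR^3\setminus0$.
The antilinear maps
\[
 c(z_1,z_2)=(\bar z_1,\bar z_2),\qquad J(z_1,z_2)=(-\bar z_2,\bar z_1)
\]
commute, and cover $\diag(1,-1,1)$ and $-\Id$ respectively.
Moreover $J$ commutes with $\mathrm{SU}(2)$ and $J^2=-1$.
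Hence $\mathrm O(3)=\mathrm{SO}(3)\times\{\pm\Id\}$ acts on all even powers of $H$, with $-\Id$ acting by $J$.

For $m\in\{2,-4\}$ let $\vartheta$ be the standard connection form on $S(H^{|m|})$.
It is rotation invariant, pulled back from the unit sphere, and has period $2\pi$.
Where $V>0$, put
\begin{equation}\label{eq:GH}
 g^{(m)}=V|dy|^2+V^{-1}\vartheta^2,\qquad V=1+\frac{m}{2|y|}.
\end{equation}
We need the following facts. See~\cite{AH,GM} and~\cite[\S3]{Foscolo} for the metrics, and~\cite{Hitchin} for the harmonic forms.

\begin{itemize}
\item[(TN)] The pull-back of $g^{(2)}$ to $\CC^2\setminus0$ extends to a complete hyperk\"ahler metric on $\TN=\CC^2$, the Taub-NUT metric.
The isometry $J$ preserves the three K\"ahler forms.
The space of $L^2$ harmonic two-forms is spanned by $d(V^{-1}\vartheta)$, on which $J$ acts by $-1$.

\item[(AH)] The Atiyah-Hitchin manifold $\AH$ is a complete hyperk\"ahler four-manifold with an isometric $\mathrm{SO}(3)$-action.
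Outside a compact set it is equivariantly diffeomorphic to the part of $S(H^4)/J$ where $|y|$ is large.
There its metric differs from $g^{(-4)}$ by a tensor which decays exponentially with all derivatives.
Its universal cover $\tAH$ is a double cover, with end $S(H^2)/J$.
The $L^2$ harmonic two-forms on $\tAH$ form a line on which the deck transformation acts by $-1$, so $\AH$ has none.
\end{itemize}

In particular $\pi_1(\AH)=\ZZ_2$ is generated by a circle fibre of the end.
Both spaces have bounded geometry, cubic volume growth and curvature $O(|y|^{-3})$.

\begin{Lem}\label{lem:liouville}
Let $X=\AH$ or $\TN$. Let $h$ be a one-form or a symmetric two-tensor on $X\times\RR^s$ with $\Delta_Lh=0$.
Suppose that $h$ is bounded, and that $|h|\le C|y|^{-1/2}$ for large $|y|$.
If $X=\TN$, suppose also that $h$ is invariant under the product of $J$ and an isometry of $\RR^s$.
Then $h=0$.
\end{Lem}

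\begin{proof}
Orient $X$ so that the K\"ahler forms trivialize $\Lambda^+$. Then $S^2_0T^*X=\Lambda^+\otimes\Lambda^-$ is a sum of three copies of $\Lambda^-$.
Thus $h$ has components which are functions, one-forms and anti-self-dual two-forms on $X$, depending on a point of $\RR^s$.
On each of them $\Delta_L$ acts as $D-\Delta_{\RR^s}$, where $D$ is the Hodge Laplacian of $X$.

We apply~\cite[Lemma~A.1]{Walpuski}.
It concerns a non-negative, formally self-adjoint, uniformly elliptic second order operator $D$ with $C^1$-bounded coefficients, on a bundle and manifold of bounded geometry with subexponential volume growth.
It states that bounded solutions of $(D-\Delta_{\RR^s})h=0$ are constant along $\RR^s$.
So the components of $h$ are decaying solutions of $D\phi=0$ on $X$.
The functions and one-forms vanish by Bochner's formula and the maximum principle.
By (TN), (AH) and the invariance assumption, it remains to show that each anti-self-dual component $\phi$ is closed and in $L^2$.

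We first make an observation. Suppose that a continuous function $w\ge0$ on the end is $O(|y|^{-\gamma_0})$ for some $\gamma_0>0$, and is smooth with $\Delta w\ge-C|y|^{-3}w$ where it is positive.
Then $w=O(|y|^{-\gamma})$ for all $\gamma\in(0,1)$.
Indeed, $\Delta|y|^{-\gamma}=-(\gamma(1-\gamma)+o(1))|y|^{-\gamma-2}$.
Fix $0<\gamma'<\min(\gamma_0,1)$.
For all $\tau>0$ the function $\psi=|y|^{-\gamma}+\tau|y|^{-\gamma'}$ satisfies $\Delta\psi<-C|y|^{-3}\psi$ outside a compact set independent of $\tau$.
There $w/\psi$ has no positive interior maximum, and it tends to zero at infinity.
It is therefore bounded by its boundary values, and we let $\tau\to0$.

By the Weitzenb\"ock formula the observation applies to $|\phi|$.
If $\zeta$ is a cut-off function at radius $R$, integration by parts now gives
\[
 \int\zeta^2\big(|d\phi|^2+|d^*\phi|^2\big)\le C\int|d\zeta|^2|\phi|^2\le CR^{1-2\gamma}.
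\]
Taking $\gamma>\frac12$ shows that $\phi$ is closed.
Closed anti-self-dual forms satisfy the refined Kato inequality $|\nabla\phi|^2\ge\frac32|d|\phi||^2$~\cite{Seaman}.
With the Weitzenb\"ock formula, this shows that the observation also applies to $|\phi|^{1/2}$.
Hence $|\phi|=O(|y|^{-2\gamma})$ for all $\gamma<1$, and $\phi\in L^2$.
\end{proof}

\section{Torus bundles invariant under a finite group}\label{sec:top}

In this section we construct the underlying manifolds.
On $B=\RR^4/(4\ZZ)^4$ consider the commuting involutions
\begin{equation}\label{eq:sigma}
\begin{aligned}
 \s_1(x)&=(x_1,\,-x_2,\,2-x_3,\,-x_4), &\qquad \s_2(x)&=(2-x_1,\,x_2,\,2-x_3,\,2-x_4),\\
 \s_3(x)&=(2-x_1,\,2-x_2,\,x_3,\,-x_4), & \s_4(x)&=(-x_1,\,-x_2,\,-x_3,\,x_4).
\end{aligned}
\end{equation}
They generate a group $\G\cong\ZZ_2^4$.
The fixed point set $\Sigma_i$ of $\s_i$ consists of eight circles parallel to the $x_i$-axis. Put $\Sigma=\bigcup_i\Sigma_i$.
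Every product of two or three distinct generators translates some coordinate by $2$ and so has no fixed points.
Hence the $\Sigma_i$ are pairwise disjoint.
The only non-trivial element with fixed points in $B\setminus\Sigma$ is $\s_1\s_2\s_3\s_4$.

A circle $\ell\subset\Sigma_i$ is specified by its three constant coordinates $x_k(\ell)\in\{0,1,2,3\}$, $k\ne i$.
Each generator shifts some of them by $2$ and fixes the others. The indices of the shifted coordinates are as follows.
\begin{equation}\label{eq:shifts}
\begin{array}{c|c|c|c|c}
 &\s_1&\s_2&\s_3&\s_4\\\hline
 \Sigma_1&\emptyset&\{4\}&\{2\}&\{3\}\\
 \Sigma_2&\{4\}&\emptyset&\{4\}&\{1,3\}\\
 \Sigma_3&\{2\}&\{4\}&\emptyset&\{1,2\}\\
 \Sigma_4&\{3\}&\{1,3\}&\{1,2\}&\emptyset
\end{array}
\end{equation}
Thus the stabilizer $\G_\ell$ of $\ell\subset\Sigma_i$ is $\langle\s_i\rangle$ for $i\ne2$, and $\langle\s_2,\s_1\s_3\rangle$ for $i=2$.
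In both cases $\G_\ell/\langle\s_i\rangle$ acts freely on $\ell$.

Put $s=n-4$. We fix two-forms $\omega_1,\dots,\omega_s$ on $B$:
\[
 \omega_1=dx_1\wedge dx_3,\quad\omega_2=dx_2\wedge dx_4\quad(n=6),\qquad\quad
 \omega_j=dx_j\wedge dx_4\quad(n=7).
\]
To each $i\in\{1,2,3,4\}$ we attach the following data.
\begin{equation}\label{eq:data}
\begin{array}{c|cccc|cccc}
 &\multicolumn{4}{c|}{n=6}&\multicolumn{4}{c}{n=7}\\
 i&1&2&3&4&1&2&3&4\\\hline
 j(i)&1&2&1&2&1&2&3&1\\
 i'&3&4&1&2&4&4&4&1\\
 m_i&-4&-4&-4&-4&-4&-4&-4&2\\
 I_i&\{2\}&\{1\}&\{1,2\}&\{1,2\}&\{3\}&\{1\}&\{1\}&
\end{array}
\end{equation}
Along $\Sigma_i$ we shall insert the instanton with $m=m_i$, using the $j(i)$-th circle of the fibre.
The index $i'$ is determined by $\omega_{j(i)}=\pm dx_i\wedge dx_{i'}$.
The set $I_i$ is chosen so that it meets the entry $(\Sigma_i,\s_l)$ of \eqref{eq:shifts} in an odd number of elements exactly when $l=i'$.

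Define characters $\chi_j$ of $\G$ by $\gamma^*\omega_j=\chi_j(\gamma)\omega_j$.
If $\omega_j=dx_p\wedge dx_q$, then $\chi_j(\s_l)=-1$ exactly for $l\in\{p,q\}$.
So $\chi_{j(i)}(\s_i)=-1$, and if $m_i=-4$ then $\chi_j(\s_i)=1$ for all $j\ne j(i)$.
By a \emph{$\chi$-bundle} we mean a Hermitian line bundle over an invariant open subset of $B$, with an isometric lift of the $\G$-action in which $\gamma$ is complex linear if $\chi(\gamma)=1$ and antilinear if $\chi(\gamma)=-1$.
Tensor products of $\chi$-bundles are $\chi$-bundles, and so are their inverses, which we identify with their conjugates.

\medskip\noindent\textit{Bundles of constant curvature.}
Let $L_j$ be a line bundle over $B$ with a connection form whose differential is $\frac{2\pi}{16}\omega_j$.
Then
\[
 F_j=\bigotimes_{\gamma\in\G}(\gamma^*L_j)^{\chi_j(\gamma)}
\]
is a $\chi_j$-bundle, with $\G$ permuting the factors. It has an invariant connection of curvature $2\pi\omega_j$.

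\medskip\noindent\textit{Monopole bundles.}
Suppose $m_i=-4$, and give each circle $\ell\subset\Sigma_i$ the sign $\prod_{k\in I_i}(-1)^{\lfloor x_k(\ell)/2\rfloor}$.
These signs are reversed by $\s_{i'}$ and preserved by the other generators.
Forgetting $x_i$ maps $\Sigma_i$ to eight points of a three-torus.
Choose $k\in I_i$. The four circles through these points in the $x_k$-direction are cut into eight open segments, each with one positive and one negative end.
Orient the segments from positive to negative, and co-orient them using an orientation of the three-torus.

The preimage $C_i$ of the segments is a $\G$-invariant co-oriented submanifold of codimension two, closed in $B\setminus\Sigma_i$.
Among the generators only $\s_i$ reverses the orientation of the three-torus.
So $\G$ acts on the co-orientation by $\chi_{j(i)}$.
Regard the normal bundle of $C_i$ as a complex line bundle and pull it back to an invariant tubular neighbourhood.
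Use the tautological section to glue it to the trivial bundle on the complement of $C_i$.
This gives a $\chi_{j(i)}$-bundle $D_i$ over $B\setminus\Sigma_i$.
It has an invariant unit section off $C_i$, and degree $\pm2$ on small spheres linking the circles of $\Sigma_i$.

In the remaining case $n=7$, $i=4$, we put $D_4=f^*H$, where
\[
 f=\big(\sin\tfrac{\pi x_1}2,\ \sin\tfrac{\pi x_2}2,\ \sin\tfrac{\pi x_3}2\big):B\setminus\Sigma_4\to\RR^3\setminus0 .
\]
This bundle has degree $\pm1$ on the linking spheres.
The generators $\s_1,\dots,\s_4$ act on $f$ by $\diag(1,-1,1),\Id,\Id,-\Id$, and we lift them to $D_4$ by $c,1,1,J$.
The lifts commute. The first three are involutions and the last has square $-1$.
Hence $D_4^2$ is a $\chi_1$-bundle.

\medskip\noindent\textit{The torus bundle.}
For $N\ge1$ define $\chi_j$-bundles
\begin{equation}\label{eq:Pj}
 K_j=\bigotimes_{i:\,j(i)=j}D_i^2,\qquad P_j=F_j^{4N}\otimes K_j ,
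\end{equation}
with one modification: if $n=6$, we multiply the action of $\s_1$ on $K_1$ by $-1$.
Let $P\to B\setminus\Sigma$ be the fibre product of $S(P_1),\dots,S(P_s)$. It is an $n$-manifold on which $\G$ acts.

Our metrics will depend on a parameter $t$ in a closed ball $\cT\subset\RR^n$, to be chosen in section~\ref{sec:balance}. Put
\[
 a_k=\exp t_k,\qquad b_j=\exp t_{4+j},\qquad g_B=\sum_{k=1}^4a_k^2\,dx_k^2,\qquad \eps=N^{-2}.
\]
Near $\ell\subset\Sigma_i$ we use the normal coordinates $z=(a_k(x_k-x_k(\ell)))_{k\neq i}\in\RR^3$ and put $r=|z|$.
Fix $r_0>0$ so small that, for all $t\in\cT$, the tubes $U_\ell=\{r\le3r_0\}$ are embedded and disjoint and miss a fixed non-empty open subset of $B$.
The group $\G_\ell$ acts on $z$ through $\mathrm O(3)$, with determinant $\chi_{j(i)}$.
We regard $H$ as a bundle over $U_\ell\setminus\ell$ by means of $z$.

\begin{Lem}\label{lem:normal}
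For $\ell\subset\Sigma_i$ there is a $\G_\ell$-equivariant isomorphism $K_{j(i)}\cong H^{\pm|m_i|}$ over $U_\ell\setminus\ell$.
\end{Lem}

\begin{proof}
For the right choice of sign, $L=H^{\mp|m_i|/2}\otimes\bigotimes_{j(l)=j(i)}D_l$ has degree zero on the linking spheres.
It is therefore topologically trivial on $U_\ell\setminus\ell\simeq S^2\times S^1$.
The group $\G_\ell$ acts on $L$; if $m_i=2$, the signs $\s_4^2=-1$ on $D_4$ and on $H$ cancel.
Subtracting an averaged primitive of the curvature from an invariant connection gives an invariant flat connection on $L$.

The parallel sections over a punctured normal ball form a complex line, on which $\s_i$ acts as an antilinear involution.
Let $\pm\varsigma$ be its fixed unit vectors.
Then $\varsigma^2$ is a well-defined unit section of $L^2$, and it is invariant because $\G_\ell$ is abelian.
This gives the isomorphism.
In the modified case $n=6$, $i=1$, we have $\G_\ell=\langle\s_1\rangle$ and use $\sqrt{-1}\,\varsigma^2$ instead.
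\end{proof}

Choose these isomorphisms for one circle in each $\G$-orbit and transport them by $\G$.
Give $K_j$ an invariant connection which is the standard one on the tubes around $\Sigma_i$ whenever $j(i)=j$.
Denote its curvature by $\Phi_j$.
These choices are independent of $N$.
They can be made smoothly in $t$, since parallel transport along segments in $\cT$ identifies the bundles $H$ for different $t$ equivariantly.
The resulting connection forms on $P$ satisfy
\begin{equation}\label{eq:dtheta}
 d\theta_j=8\pi N\omega_j+\Phi_j,\qquad \gamma^*\theta_j=\chi_j(\gamma)\theta_j .
\end{equation}

Let $\ell\subset\Sigma_i$. The bundles $P_j$ with $j\ne j(i)$ are defined along $\ell$.
Let $Z_\ell\to\ell$ be the fibre product of their circle bundles, a manifold of dimension $s$.
The bundle $F_{j(i)}^{4N}|_\ell$ has a parallel $\G_\ell$-invariant section, namely the square of the $\s_i$-fixed unit vectors of $F_{j(i)}^{2N}|_\ell$.
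Radial parallel transport and Lemma~\ref{lem:normal} now give a $\G_\ell$-equivariant identification
\begin{equation}\label{eq:product}
 P|_{U_\ell\setminus\ell}\cong S(H^{|m_i|})|_{0<r\le3r_0}\times Z_\ell ,
\end{equation}
under which
\begin{equation}\label{eq:alpha}
 \theta_{j(i)}=\pm\vartheta+\alpha_{j(i)},\qquad \theta_j=\theta_j|_{Z_\ell}+\alpha_j\quad(j\ne j(i)).
\end{equation}
Here the $\alpha_j$ are smooth one-forms on $U_\ell$ which vanish at the points of $\ell$, and each of their $C^k$-norms is $O(N)$.

If $m_i=-4$, then $\s_i$ acts trivially on $Z_\ell$.
Indeed, for $j\neq j(i)$ its action on a fibre of $P_j|_\ell$ is the tensor square of a complex linear involution.
We set $z=\eps b_{j(i)}y$ and replace the part of $P/\G$ over the tube by the part $r\le3r_0$, core included, of
\begin{equation}\label{eq:models}
 (\AH\times Z_\ell)\big/\big(\G_\ell/\langle\s_i\rangle\big)\quad\text{if }m_i=-4,\qquad
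 \big((\TN/{\pm1})\times Z_\ell\big)\big/\langle\s_4\rangle\quad\text{if }m_i=2 .
\end{equation}
For large $N$ this defines a closed connected $n$-dimensional orbifold $Q$, which varies smoothly with $t$.

\begin{Prop}\label{prop:cover}
The orbifold $Q$ has a covering of degree at most $32$ by a closed simply connected manifold.
\end{Prop}

We prove this separately in the two dimensions.

\subsection{The case \texorpdfstring{$n=6$}{n=6}}

At a fixed point of $\s_1\s_2\s_3\s_4$ in $B$, the unmodified action on the fibre of $P_1$ is trivial, being the tensor square of a linear involution.
The modified action is therefore $-1$. So $\G$ acts freely on $P$.
The pieces \eqref{eq:models} are smooth too, and $Q$ is a manifold.

The fundamental group of $Q$ is a quotient of $\pi_1(P/\G)$, because $\pi_1(\AH)$ is generated by a loop in the end.
Let $W$ be the group of all lifts of elements of $\G$ to $\RR^4$, and let $\widetilde P$ be the pull-back of $P$ to the complement of the preimage of $\Sigma$ in $\RR^4$.
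This complement is simply connected, so $\pi_1(\widetilde P)$ is abelian and generated by the $s$ fibre circles.
We have an exact sequence
\[
 1\to\pi_1(\widetilde P)\to\pi_1(P/\G)\to W\to1 .
\]
Each fibre circle can be moved into one of the inserted instantons.
So the image $A$ of $\pi_1(\widetilde P)$ in $\pi_1(Q)$ has order at most $2^s$.

The group $W$ is generated by those lifts of the $\s_i$ which fix a line, since each coordinate translation by $4$ is a product of two of them.
Such a lift is represented by a loop in the end of an inserted instanton.
The fundamental group of that instanton is generated by a fibre circle, so the loop lies in $A$.
Hence $\pi_1(Q)=A$, and the universal cover has degree at most $4$.

\subsection{The case \texorpdfstring{$n=7$}{n=7}}

Put $\G_0=\langle\s_1,\s_2,\s_3\rangle$ and $P_1'=F_1^{2N}\otimes D_1\otimes D_4$, so that $P_1=(P_1')^2$.
Let $P'$ be the fibre product of $S(P_1')$, $S(P_2)$ and $S(P_3)$.
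The group $\G_0$ acts on $P'$, and it acts freely on $B\setminus\Sigma$.
Thus $P'/\G_0$ is a manifold which covers $P/\G$ with degree four.
We extend this covering over the pieces \eqref{eq:models}.

Let $\ell\subset\Sigma_i$ with $i\in\{2,3\}$. Then $\G_\ell\subset\G_0$, and $\s_i$ acts trivially on each factor of $P_1'|_\ell$.
For $F_1^{2N}$ this holds because it is a square, and for $D_4$ it holds by definition.
For $D_1$ it holds because $C_1$ misses $\ell$: the coordinates $x_2,x_4$ are even on $C_1$, whereas $x_4$ is odd on $\Sigma_2$ and $x_2$ is odd on $\Sigma_3$.
So we can use the first model in \eqref{eq:models} with $Z_\ell$ replaced by its double cover.

Let $\ell\subset\Sigma_i$ with $i\in\{1,4\}$.
On each punctured normal ball, the identification $P_1\cong H^{\pm|m_i|}$ is the square of an isomorphism $P_1'\cong H^{\pm|m_i|/2}$, unique up to sign.
For $i=1$ this isomorphism commutes with $\s_1$.
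This is true for the chosen circle by construction, and for its translates because the lifts of the generators to $P_1'$ commute.
Hence, over the tube, $P'/\G_0$ is a bundle over $Z_\ell$ with structure group $\{\pm1\}$.
Its fibre is $S(H^2)/J$ if $i=1$ and $S(H)$ if $i=4$.
We fill it with $\tAH$, respectively $\TN$. The element $-1$ extends as the deck transformation, respectively as $-1$ on $\CC^2$.

The result is a smooth closed connected manifold covering $Q$ with degree four.
The argument given for $n=6$, applied to $P'$ and $\G_0$, shows that its fundamental group has order at most $8$.
This completes the proof of Proposition~\ref{prop:cover}.

\section{Einstein metrics on the glued spaces}

We now solve $\Ric=\eps g$ on $Q$. All constants are independent of $N$ and of $t\in\cT$, and $N$ is taken large.

\subsection{Approximate solutions}

On $P$ consider the coframe and metric
\[
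 e^k=a_k\,dx_k,\qquad e^{4+j}=\eps b_j\theta_j,\qquad \hat g=\sum_{\alpha=1}^n(e^\alpha)^2 .
\]
We identify tensors on $P$ with their components in this coframe.
The form $e^k$ changes sign under the three generators other than $\s_k$, and $e^{4+j}$ transforms by $\chi_j$.
These $n$ characters are distinct and non-trivial.
So there is no non-zero constant invariant one-form, and the constant invariant symmetric tensors form the space $\cD\cong\RR^n$ of diagonal matrices.

Near $\ell\subset\Sigma_i$ write $b=b_{j(i)}$, and let $g_X$ be the metric of the instanton in \eqref{eq:models}. Put
\[
 g_\ell=(\eps b)^2g_X+g_Z,\qquad \hat g_\ell=|dz|^2+(\eps b\vartheta)^2+g_Z,\qquad
 g_Z=a_i^2dx_i^2+\sum_{j\ne j(i)}(\eps b_j\theta_j|_{Z_\ell})^2 .
\]
The metric $g_Z$ on $Z_\ell$ is flat, so $g_\ell$ is Ricci-flat.
Let $u=\hat g-\hat g_\ell$ and $v=g_\ell-\hat g_\ell$.
Fix a large constant $R$ and a cut-off function $\zeta:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
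Define a metric $g$ on $Q$ by
\begin{equation}\label{eq:approx}
 g=\hat g_\ell+\big(1-\zeta(r/R\eps)\big)\,u+\zeta(r/r_0)\,v\qquad\text{for }R\eps\le r\le2r_0 ,
\end{equation}
by $g=g_\ell$ further inside, and by $g=\hat g$ elsewhere.

Let $\rho$ be equal to $r$ where $R\eps\le r\le3r_0$, to $R\eps$ further inside, and to $3r_0$ outside the tubes.
From now on, $T=O(\eps^p\rho^q)$ means that $\rho^k|\nabla^kT|\le C_k\eps^p\rho^q$ for all $k\ge0$.
By \eqref{eq:alpha}, \eqref{eq:GH} and (AH), for $r\ge R\eps$ we have
\begin{equation}\label{eq:uv}
 u=O(\eps^{1/2}\rho),\qquad
 v=\eps\,\frac{m_ib}{2r}\big(|dz|^2-(\eps b\vartheta)^2\big)+O(\eps^2\rho^{-2}).
\end{equation}
By \eqref{eq:dtheta},
\begin{equation}\label{eq:de}
 \rho\, de^{4+j}=O(\eps^{1/2}\rho+\eps\rho^{-1}),
\end{equation}
where the factor $\rho$ is treated as a weight and is not differentiated.
So all the metrics above are uniformly equivalent for $r\geq R\eps$, and any of them may be used in the $O$-notation.
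The function $\rho$ is uniformly Lipschitz, and the curvature of $g$ is $O(\rho^{-2})$ on all of $Q$.

Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\cD$. For $\omega_j=dx_p\wedge dx_q$ and $1\le i\le4$ put
\begin{equation}\label{eq:weights}
\begin{aligned}
 \mathbf v_j&=\mathbf e_{4+j}-\mathbf e_p-\mathbf e_q, &\qquad \beta_j&=32\pi^2\exp\big(2\langle\mathbf v_j,t\rangle\big),\\
 \mathbf w_i&=\mathbf e_{4+j(i)}-\sum_{k\le4,\ k\ne i}\mathbf e_k, & \mu_i&=-\frac{\pi m_i}{8}\exp\langle\mathbf w_i,t\rangle .
\end{aligned}
\end{equation}

\begin{Prop}\label{prop:ricci}
On $Q$ we have $\Ric_g=O(\eps+\eps^{3/2}\rho^{-2})$. Where $\rho\ge2R\eps$,
\[
 \Ric_g=\eps E_t+O(\eps^{3/2}\rho^{-2}).
\]
Here $E_t$ is a smooth $\G$-equivariant matrix-valued function on $B$, independent of $N$ and smooth in $t$. Its mean value over $B$ is
\begin{equation}\label{eq:mean}
 \bar E(t)=\sum_{j=1}^s\beta_j\mathbf v_j-\sum_{i=1}^4\mu_i\mathbf w_i .
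\end{equation}
\end{Prop}

\begin{proof}
Where $\rho\le2R\eps$ we have $g=g_\ell+O(\eps^{3/2})$, so $\Ric_g=O(\eps^{3/2}\rho^{-2})$.

Next we insert $\Omega^j=8\pi\eps^{1/2}b_j\omega_j+\eps b_j\Phi_j$ into \eqref{eq:KK}.
The $\omega_j$ are parallel and mutually orthogonal, and $\Phi_j=O(\rho^{-2})$. Therefore
\begin{equation}\label{eq:richat}
 \Ric_{\hat g}=\eps\sum_j\beta_j\mathbf v_j+\eps Y+\eps^2q(\Phi)+O(\eps^{3/2}\rho^{-2}).
\end{equation}
Here $q$ is quadratic, and $Y$ has only the mixed components $\frac12b_j\sum_l\partial_l(\Phi_j)_{kl}$.
The standard curvature form $d\vartheta$ is co-closed, so $Y$ extends smoothly to $B$.

Suppose $2R\eps\le r\le r_0$, so that $g=\hat g_\ell+u+v$.
The mixed second difference of the Ricci operator is bounded by the product of the increments. By \eqref{eq:uv},
\[
 \Ric_g-\Ric_{\hat g}-\Ric_{g_\ell}+\Ric_{\hat g_\ell}
 =O\big(\rho^{-2}\cdot\eps^{1/2}\rho\cdot\eps\rho^{-1}\big)=O(\eps^{3/2}\rho^{-2}).
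\]
We have $\Ric_{g_\ell}=0$.
By \eqref{eq:KK}, the components of $\Ric_{\hat g_\ell}$ in its own coframe are the terms of $\eps^2q(\Phi)$ which are quadratic in $d\vartheta$.
The other terms of $\eps^2q(\Phi)$ are $O(\eps^2\rho^{-2})$, and the change of coframe contributes $O(\eps^{5/2}\rho^{-3})$.
Both errors are $O(\eps^{3/2}\rho^{-2})$.
So in this region the expansion holds with $E_t=\sum_j\beta_j\mathbf v_j+Y$.

Suppose $\rho\ge r_0$. Then $\eps^2q(\Phi)=O(\eps^2)$, and on the tube around $\ell\subset\Sigma_i$,
\[
 g=\hat g-\eps\varphi_\ell\mathbf w_i+O(\eps^{3/2}),\qquad \varphi_\ell=\zeta(r/r_0)\,\frac{m_ib}{2r}.
\]
The connection coefficients of $\hat g$ are $O(\eps^{1/2})$ here, so we may use the Euclidean linearization of the Ricci operator.
For any function $\varphi(z)$, the tensor $-\varphi\mathbf w_i$ has trace $2\varphi$ and divergence $d\varphi$.
It is thus annihilated by the Euclidean Bianchi operator, and by \eqref{eq:bianchi} its linearized Ricci tensor is $\frac12(\Delta\varphi)\mathbf w_i$.
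The expansion therefore holds everywhere with
\[
 E_t=\sum_j\beta_j\mathbf v_j+Y+\frac12\sum_i\sum_{\ell\subset\Sigma_i}(\Delta\varphi_\ell)\,\mathbf w_i ,
\]
where $\Delta\varphi_\ell$ denotes the smooth function supported in $r_0\le r\le2r_0$.

The mean of $Y$ is invariant and has no diagonal entries, so it vanishes.
By the divergence theorem, the integral of $\Delta\varphi_\ell$ over a normal ball is $2\pi m_ib$.
The set $\Sigma_i$ has total length $32a_i$, and $B$ has volume $256\,a_1a_2a_3a_4$.
So the coefficient of $\mathbf w_i$ in the mean is $\pi m_ib\,a_i/(8a_1a_2a_3a_4)=-\mu_i$.
\end{proof}

\subsection{The averaged Einstein equation}\label{sec:balance}

\begin{Prop}\label{prop:balance}
The map $\bar E:\RR^n\to\cD$ defined by \eqref{eq:mean} is a diffeomorphism onto an open set, and $\bar E(t_*)=\Id$ for some $t_*$.
\end{Prop}

\begin{proof}
Regard $\sum\beta_j\mathbf v_j-\sum\mu_i\mathbf w_i=\Id$ as a system of $n$ linear equations for the $n$ unknowns $\beta_j,\mu_i$.
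For $n=6$ it reads
\[
 \beta_1-\mu_1-\mu_3=1,\qquad \beta_2-\mu_2-\mu_4=1,\qquad \sum_{l\ne i}\mu_l-\beta_{j(i)}=1\quad(1\le i\le4).
\]
Eliminating the $\beta_j$ gives $\mu_1=\mu_3=\mu_2+\mu_4-2$ and $\mu_2=\mu_4=\mu_1+\mu_3-2$.
For $n=7$ it reads
\begin{gather*}
 \beta_1-\mu_1-\mu_4=1,\qquad \beta_2-\mu_2=1,\qquad \beta_3-\mu_3=1,\\
 \sum_{l\ne i}\mu_l-\beta_i=1\quad(1\le i\le3),\qquad \sum_{l\le3}(\mu_l-\beta_l)=1 .
\end{gather*}
Adding the first three equations to the last gives $\mu_4=-4$.
The others then become $\mu_2+\mu_3-\mu_1=2$ and $\mu_1+\mu_3-\mu_2=\mu_1+\mu_2-\mu_3=6$.
In each dimension there is exactly one solution:
\[
\begin{array}{c|c|c}
 n&(\beta_j)&(\mu_i)\\\hline
 6&(5,5)&(2,2,2,2)\\
 7&(3,5,5)&(6,4,4,-4)
\end{array}
\]
By uniqueness, the $\mathbf v_j$ and $\mathbf w_i$ form a basis of $\RR^n$.
So \eqref{eq:weights} defines a diffeomorphism from $\RR^n$ onto the orthant $\{\beta_j>0,\ m_i\mu_i<0\}$.
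The solution lies in this orthant.
\end{proof}

We take $\cT$ to be a closed ball centred at $t_*$.

\begin{remark}
We have $\bar E=-\frac12\nabla S$ for $S(t)=2\sum_i\mu_i-\sum_j\beta_j$.
Thus $t_*$ is a critical point of $S$ at fixed volume, as in the variational description of left-invariant Einstein metrics used in~\cite{NR,BCHL}.
The term $-\sum_j\beta_j$ is the scalar curvature of a left-invariant metric on the nilpotent group defined by the $\omega_j$.
The other term comes from the masses of the instantons, and it makes the critical value $S(t_*)=n$ positive.
\end{remark}

\subsection{The linearized equation}

For $p\in Q$, pull back $\rho(p)^{-2}g$ by the exponential map to a ball of small fixed radius in the tangent space, using an orbifold chart if necessary.
These metrics are uniformly controlled with all derivatives, since the curvature is $O(\rho^{-2})$.
For a tensor $T$ let $|T|_{k,p}$ be the $C^{k,1/2}$-norm, on this ball, of the components of $T$ in a radially parallel $g$-orthonormal frame. Put
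\[
 \|T\|=\sup_p\rho(p)^{1/2}|T|_{2,p},\qquad \|T\|'=\sup_p\rho(p)^{5/2}|T|_{0,p}.
\]
The interior Schauder estimates give
\begin{equation}\label{eq:schauder}
 \|h\|\le C\big(\|\Delta_Lh\|'+\sup\rho^{1/2}|h|\big),
\end{equation}
and likewise for $\nabla^*\nabla$ on one-forms.

Fix a smooth $\G$-invariant function $\eta\ge0$ on $B$, with mean value $1$ and support outside all the tubes.
For $\kappa\in\cD$ we regard $\eta\kappa$ as a tensor on $Q$.
Let $\cX$ be the space of symmetric two-tensors of class $C^{2,1/2}$ which are $L^2$-orthogonal to $\eta\cD$, and define
\[
 \cL:\cX\oplus\cD\to C^{0,1/2}(S^2T^*Q),\qquad \cL(h,\kappa)=\tfrac12\Delta_Lh+\eta\kappa .
\]
This operator has index zero, because $\Delta_L$ has index zero and $\cX$ has codimension $\dim\cD$.

\begin{Lem}\label{lem:limit}
Let $N_\nu\to\infty$ and $t_\nu\to t$. Let $(h_\nu,\kappa_\nu)\in\cX\oplus\cD$ be such that $\|h_\nu\|+|\kappa_\nu|$ is bounded.
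Suppose that $\cL(h_\nu,\kappa_\nu)$ converges, uniformly over compact subsets of $B\setminus\Sigma$, to a smooth matrix-valued function $\Psi$ on $B$.
Then $\kappa_\nu$ converges to the mean value of $\Psi$.
If $\Psi=0$, then $h_\nu\to0$ uniformly over compact subsets of $B\setminus\Sigma$.
\end{Lem}

\begin{proof}
It suffices to prove the conclusions for a subsequence of any given subsequence.
Over a small ball in $B\setminus\Sigma$, trivialize $P$ by radial parallel transport, pass to the universal cover of the fibres, and use arc length coordinates on them.
By \eqref{eq:uv} and \eqref{eq:de}, the metric and the coframe converge smoothly to the Euclidean metric and a parallel coframe.
The components of $h_\nu$ are bounded in $C^{2,1/2}$ and periodic in the fibre coordinates, with periods tending to zero.
So a subsequence converges in $C^2_{\mathrm{loc}}$ to a $\G$-equivariant function $h$ on $B\setminus\Sigma$.
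We may also assume that $\kappa_\nu\to\kappa$. Then
\[
 -\tfrac12\Delta h+\eta\kappa=\Psi\quad\text{on }B\setminus\Sigma,\qquad |h|\le Cr^{-1/2}\quad\text{near }\Sigma.
\]
This equation holds on all of $B$ in the sense of distributions.
Indeed, $\Sigma$ has codimension three, so cutting off a test function at distance $\tau$ from $\Sigma$ produces an error of at most $C\tau^{-2}\tau^{-1/2}\tau^3$.
Integrating over $B$ shows that $\kappa$ is the mean of $\Psi$.

If $\Psi=0$, then $h$ is harmonic and hence constant. By equivariance $h\in\cD$.
The orthogonality condition defining $\cX$ passes to the limit and gives $h=0$.
\end{proof}

\begin{Prop}\label{prop:linear}
For large $N$ and all $t\in\cT$, the operator $\cL$ is invertible and
\[
 \|h\|+|\kappa|\le C\|\cL(h,\kappa)\|' .
\]
Moreover $\|\xi\|\le C\|\nabla^*\nabla\xi\|'$ for all one-forms $\xi$ on $Q$.
\end{Prop}

\begin{proof}
Invertibility follows from the estimate, since the index is zero.
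Suppose the estimate fails.
Then there are $N_\nu\to\infty$, $t_\nu\to t$ and $(h_\nu,\kappa_\nu)$ with $\|h_\nu\|+|\kappa_\nu|=1$ and $\|\cL(h_\nu,\kappa_\nu)\|'\to0$.
By Lemma~\ref{lem:limit}, $\kappa_\nu\to0$ and $h_\nu\to0$ away from $\Sigma$.
By \eqref{eq:schauder} there are points $p_\nu$ such that, with $\rho_\nu=\rho(p_\nu)$,
\[
 \rho_\nu^{1/2}|h_\nu(p_\nu)|\ge C^{-1}.
\]
Necessarily $\rho_\nu\to0$. We may assume that all $p_\nu$ lie in the piece \eqref{eq:models} belonging to one circle $\ell$.
Rescale the metric by $\rho_\nu^{-2}$, and rescale $h_\nu$ so that its pointwise norm is multiplied by $\rho_\nu^{1/2}$.
After passing to a subsequence there are two cases.

Suppose $\rho_\nu/\eps_\nu\to\infty$.
By \eqref{eq:uv} and \eqref{eq:de}, the argument of Lemma~\ref{lem:limit} applies to the rescaled data.
It gives a non-zero harmonic matrix-valued function $h$ on $(\RR^3\setminus0)\times\RR$ with $|h|\le Cr^{-1/2}$.
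As before, $h$ extends harmonically to $\RR^4$.
Its mean value over a ball of radius $\tau$ is at most $C\tau^{-1/2}$.
Letting $\tau\to\infty$ gives $h=0$, a contradiction.

Suppose $\rho_\nu/\eps_\nu$ converges.
Lift to $X\times\RR^s$, where $X$ is $\AH$ or $\TN$ and $\RR^s$ is the universal cover of $Z_\ell$, with origin at the position of $p_\nu$.
By \eqref{eq:uv} the rescaled metrics converge smoothly on compact sets to a multiple of the product metric.
A subsequence of the tensors converges to a non-zero solution of $\Delta_Lh=0$ with the bounds required in Lemma~\ref{lem:liouville}.
If $X=\TN$, then $\s_4$ has fixed points in every fibre of $Z_\ell\to\ell$, and these fibres have bounded rescaled diameter.
We may therefore move the origin to such a point, and the limit is invariant under $J\times\diag(1,-1,-1)$.
For either instanton this contradicts Lemma~\ref{lem:liouville}.

The proof for one-forms is the same. In the first step the limit on $B$ is a constant invariant one-form, and hence zero.
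\end{proof}

\subsection{The nonlinear equation}\label{sec:proof}

Consider the gauge-fixed Einstein operator
\[
 \mathcal E(h)=\Ric_{g+h}-\eps(g+h)+\delta^*_{g+h}\cB_gh .
\]
By \eqref{eq:bianchi},
\[
 \mathcal E(h)=\Ric_g-\eps g+\tfrac12\Delta_Lh-\eps h+\mathcal N(h).
\]
The remainder $\mathcal N(h)$ is a sum of terms of the types $h*\nabla^2h$ and $\nabla h*\nabla h$, and of curvature times $h*h$, with coefficients depending smoothly on $h$.
Since $\rho\ge R\eps$,
\begin{equation}\label{eq:quadratic}
 \|\mathcal N(h_1)-\mathcal N(h_2)\|'\le C\eps^{-1/2}\big(\|h_1\|+\|h_2\|\big)\|h_1-h_2\|
\end{equation}
whenever $\eps^{-1/2}\|h_1\|$ and $\eps^{-1/2}\|h_2\|$ are small.
Also $\|\eps h\|'\le C\eps\|h\|$, and $\|\Ric_g-\eps g\|'\le C\eps$ by Proposition~\ref{prop:ricci}.

We first solve $\mathcal E(h)+\eta\kappa=0$, that is,
\begin{equation}\label{eq:fixed}
 \cL(h,\kappa)=\eps g-\Ric_g+\eps h-\mathcal N(h).
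\end{equation}
Let $C_1$ be a large constant, and consider the ball $\|h\|+|\kappa|\le C_1\eps$ in $\cX\oplus\cD$.
By Proposition~\ref{prop:linear} and \eqref{eq:quadratic}, applying $\cL^{-1}$ to the right-hand side maps this ball into the ball of half the radius, with Lipschitz constant at most $C\eps^{1/2}$.
So for large $N$ equation \eqref{eq:fixed} has a unique solution $(h_N(t),\kappa_N(t))$ in the ball.
The linearization at this solution is invertible.
For fixed $N$, the implicit function theorem and uniqueness show that $\kappa_N:\cT\to\cD$ is continuous.

Now let $N_\nu\to\infty$ and $t_\nu\to t$, and divide \eqref{eq:fixed} by $\eps$.
The pairs $\eps^{-1}(h,\kappa)$ are bounded.
By Proposition~\ref{prop:ricci} and \eqref{eq:quadratic}, the right-hand side converges to $\Id-E_t$ away from $\Sigma$.
Lemma~\ref{lem:limit} gives $\kappa/\eps\to\Id-\bar E(t)$. Since the sequences were arbitrary,
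\[
 \eps^{-1}\kappa_N\longrightarrow\Id-\bar E\qquad\text{uniformly on }\cT .
\]
By Proposition~\ref{prop:balance}, the limit has no zero on $\partial\cT$ and has degree $\pm1$.
Hence, for every large $N$, there is $t_N\in\cT$ with $\kappa_N(t_N)=0$.
For $h=h_N(t_N)$ we then have $\mathcal E(h)=0$.
Since $|h|\le C\eps^{1/2}$, this equation is elliptic, and $g'=g+h$ is a smooth orbifold metric.

It remains to remove the gauge term.
Put $\xi=\cB_gh$ and apply $\cB_{g'}$ to $\mathcal E(h)=0$. By \eqref{eq:bianchi},
\[
 \nabla_{g'}^*\nabla_{g'}\xi-\Ric_{g'}(\xi)=0 .
\]
We have $\|h\|\le C\eps$ and $\Ric_g=O(\eps\rho^{-2})$.
So this operator differs from $\nabla_g^*\nabla_g$ by at most $C\eps^{1/2}$ in the operator norm from $\|\cdot\|$ to $\|\cdot\|'$.
Proposition~\ref{prop:linear} gives $\xi=0$ for large $N$, and therefore
\[
 \Ric_{g'}=\eps g' .
\]

The metrics $g'$ and $g$ are uniformly equivalent.
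Every point of $Q$ is within distance $C\eps$ of the region $\rho\ge2R\eps$.
There $g$ is uniformly equivalent to $\hat g$, which is a Riemannian submersion with fibres of diameter at most $C\eps$ over the complement of thin tubes in $B$.
Hence $\diam(Q,g')\le C$.
Also $\diam(Q,g')\ge C^{-1}$, because the uniformly Lipschitz function $\rho$ takes the values $R\eps$ and $3r_0$.

Let $M_N$ be the closed simply connected manifold of Proposition~\ref{prop:cover}.
The metric $g'$ lifts to a smooth metric on $M_N$.
As the covering has degree at most $32$, the diameter is still bounded above and below.
The metric
\[
 g_N=\frac{g'}{(n-1)N^2}
\]
satisfies $\Ric_{g_N}=(n-1)g_N$, and its diameter is comparable to $1/N$.
This completes the proof of Theorem~\ref{thm:main}.

\begin{remark}
The construction does not decide Conjecture~\ref{conj} in dimensions four and five, nor for manifolds with a Killing spinor, such as nearly K\"ahler or nearly parallel $\mathrm G_2$-manifolds.
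The latter is the case relevant to supersymmetric compactifications.
We have not studied the spectrum of $\Delta_L$ for $g_N$.
Since $t_*$ is a saddle point of $S$ at fixed volume, we expect these metrics to have unstable modes.
\end{remark}

\end{document}
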